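# The Abelian sandpile has flat faces in every dimension and is convex in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Add $N$ grains at the origin of $\mathbb Z^d$ to a constant background $h\le 2d-2$ and stabilize. We prove that for every $d\ge2$ the set of toppled sites has $2d$ exactly flat faces of width comparable to its diameter. In particular the limit shape is never a ball. The proof rests on an exact dimensional reduction near these faces, obtained from the Green function of a random walk killed outside an octant. We also prove that in the plane the toppled set is lattice convex for every $N$, so the limit shape is convex.

## 1. Introduction

Fix $d\ge2$ and an integer $h\le 2d-2$, and put $k=2d-1-h\ge1$. Start with $h$ grains at each site of $\mathbb Z^d$ and $N$ more at the origin. A site with at least $2d$ grains topples, sending one grain to each neighbour. The process ends after finitely many topplings [FLP].

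The odometer $u(p)$ is the number of topplings at $p$, and $T_N=\{u>0\}$ is the toppled set. The final configuration is $h+N\delta_0+\Delta u$, where on any lattice $\mathbb Z^m$ we write $\Delta f(p)=\sum_{q\sim p}(f(q)-f(p))$. We assume $N>k$, so that $T_N\ne\emptyset$, and set
$$L=1+\max\{p_1:p\in T_N\}.$$
Then $L\asymp N^{1/d}$ by [FLP, Theorems 1.1 and 3.1]. A *limit shape* is a subsequential Hausdorff limit of $N^{-1/d}T_N$.

### Previous results

For $h=2d-2$ the toppled set is a cube (Fey and Redig [FR]). Inner and outer bounds for other backgrounds are in [FR, LP09, FLP]. For $h=0$, Pegden and Smart [PS] proved that the rescaled final configuration converges weak-$*$ to a density $s_\infty$. Aleksanyan and Shahgholian [AS] proved that the limit has Lipschitz boundary.

Alevy and Mkrtchyan [AM] list three open problems about the planar shape: to show that it is convex, that it has flat pieces, and that it is not a disc. Kalinin [K] recently settled the last two. He showed that for $d=2$ every limit shape coincides with a half-plane near its four extreme points on the axes. Shmalo [S], as reported in [K], restricted the possible corner angles in the plane.

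To my knowledge, planar convexity has remained open for every $h\le1$. For $d\ge3$ and $h<2d-2$, including the classical case $h=0$, I know of no result that produces a flat face or excludes a ball. Kalinin's argument uses a bound on a coordinate axis as boundary data for the Laplacian. This is not possible for $d\ge3$, where a line has zero capacity.

Fey, Levine and Peres [FLP] conjectured that, away from the origin, the central slice of a $d$-dimensional sandpile essentially matches a $(d-1)$-dimensional one. Bou-Rabee [B] proved an analogue for a constant initial configuration on a hypercube.

### New results

Constants $c,C>0$, and the meaning of "large $N$", depend only on $d$ and $h$.

**Theorem 1 (flat faces).** There is $c>0$ such that, for all large $N$,
$$u(L-x,y)=u(L-x,0)>0\qquad\text{for all }1\le x\le cL,\quad y\in\mathbb Z^{d-1},\ |y|_1\le cL .$$
On this set of sites the final height is $2d-1$, except on at most one layer $x=\text{const}$, where it is $2d-2$.

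Since $u=0$ on $\{p_1\ge L\}$, rescaling gives the following consequence. Every limit shape $K$ coincides with the half-space $\{p_1\le \ell\}$ near $\ell e_1$, where $\ell=\max_Kp_1$, and likewise in the other coordinate directions. **So in no dimension $d\ge 2$ is the limit shape a ball.** For $h=0$ we also get $s_\infty=(2d-1)\mathbf 1_{\{p_1<\ell\}}$ almost everywhere near $\ell e_1$.

**Theorem 2 (dimensional reduction).** There is $c>0$ such that the following holds for large $N$ and $1\le m<d$. Let $u_m(p)=u(p,0)$ for $p\in\mathbb Z^m$, and let $A_m=\{p\in\mathbb Z^m:|p|_\infty>(1-c)L\}$. Then $u_m$ is the least function $v:\mathbb Z^m\to\mathbb Z_{\ge0}$ that agrees with $u_m$ off $A_m$ and satisfies $\Delta v\le k$ on $A_m$.

In other words, on $A_m$ the slice is exactly the odometer of the $m$-dimensional sandpile with background $h-2(d-m)$, fed from the inner cube. This is a local form of the phenomenon conjectured in [FLP]. We do not show that the inner data come from an $m$-dimensional point source.

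**Theorem 3 (convexity).** Let $d=2$. For every $h\le2$ and every $N$,
$$T_N=\operatorname{conv}(T_N)\cap\mathbb Z^2 .$$
Every limit shape is convex. For $h=0$, the whole sequence $N^{-1/2}T_N$ converges to the support of $s_\infty$.

Convexity for $d\ge3$ is not addressed here.

### Method

One step in the proof of Theorems 1 and 2 resembles an estimate of Ballu, Boutillier, Mkrtchyan and Raschel [BBMR], who build on [AM]. For *leaky* sandpiles, they invert the odometer equation with the Green function of a killed random walk. The unknown final configuration is bounded, so it contributes at most a constant times the expected lifetime of the walk.

Without leakage that lifetime is infinite. It remains infinite if the walk is killed outside a half-space or a quadrant. We obtain enough killing by doubling a variable, a device familiar from viscosity solutions [CIL]. The difference of two copies of the odometer vanishes on three orthogonal planes, and the lifetime in an octant is finite.

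Maximizing over the remaining coordinates gives a three-dimensional inequality whose constant does not depend on $d$ or $h$. The lifetime is small enough that integrality turns the resulting estimate into an exact derivative bound. As in [B], a derivative bound then yields dimensional reduction. This brings us to the plane, where we adapt and sharpen Kalinin's argument.

Theorem 3 has a separate, topological proof.

## 2. Preliminaries

We use two published facts.

**Least action** [FLP, Lemma 2.3]. The odometer is the least $v:\mathbb Z^d\to\mathbb Z_{\ge0}$ with $N\delta_0+\Delta v\le k$. In particular $\Delta u\le k$ everywhere.

**Quadratic growth** [LP17, §4.1]. Suppose $f\ge0$ on $\mathbb Z^d$, $f(p)=0$, and $|\Delta f|\le1$ on the open ball $B(p,2r)$, where $r>1$. Then $f(q)\le C_d|q-p|^2$ on $B(p,r)$.

The odometer is invariant under permutations and sign changes of the coordinates. The next lemma is the reflection argument of [AS]; see also [K].

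**Lemma 4.** If $p_i\ge0$, then $u(p+e_i)\le u(p)$. If $i\neq j$ and $p_i\ge p_j$, then $u(p+e_i-e_j)\le u(p)$.

*Proof.* Let $\sigma$ be the reflection exchanging the two points. It preserves $\mathbb Z^d$, and the origin lies strictly on the same side of the mirror as $p$. Let $H$ be the open half-space on the other side. Put $v=\min(u,u\circ\sigma)$ on $H$ and $v=u$ elsewhere.

Where $v=u$ we have $\Delta v\le\Delta u$. Suppose $v(q)<u(q)$, so that $q\in H$ and $v(q)=u(\sigma q)$. Then $v\le u\circ\sigma$ at each neighbour $q'$ of $q$. This is clear if $q'$ is in $H$ or on the mirror. Otherwise $q'=\sigma q$, and $v(q')=u(\sigma q)<u(q)=u(\sigma q')$. Hence $\Delta v(q)\le\Delta u(\sigma q)\le k$.

Least action gives $v=u$, that is, $u\le u\circ\sigma$ on $H$. ∎

For $S\subset\mathbb Z^m$, let $o_S(p)$ be the number of neighbours of $p$ outside $S$. Let $\partial S$ be the set of edges with exactly one endpoint in $S$. The following is a form of Dhar's burning test [D].

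**Definition.** A function $f:\mathbb Z^m\to\mathbb Z$ *satisfies $(B_j)$ on $\Omega$* if every nonempty finite $S\subset\Omega\cap\{f>0\}$ contains a point $p$ with
$$\Delta f(p)+o_S(p)\ge j+1.$$

The odometer satisfies $(B_k)$ on $\mathbb Z^d\setminus\{0\}$, since otherwise $u-\mathbf 1_S$ would contradict least action.

**Lemma 5.** Suppose $f$ satisfies $(B_j)$ on $\Omega\subset\mathbb Z^m$.

(a) Let $\psi$ be integer valued, with $\psi\ge0$ and $\Delta\psi\le j$ on $\Omega$. Suppose $f\le\psi$ at all sites outside $\Omega$ adjacent to $\Omega$, and $\Omega\cap\{f>\psi\}$ is finite. Then $f\le\psi$ on $\Omega$.

(b) For every finite $S\subset\Omega\cap\{f>0\}$,
$$\sum_S\Delta f\ge(j+1-m)|S|-\tfrac12|\partial S|.$$

*Proof.* (a) Suppose not, and let $S$ be the set where $f-\psi$ attains its positive maximum over $\Omega$. By integrality, $\Delta(f-\psi)\le-o_S$ on $S$. So $\Delta f+o_S\le j$ on $S$, contradicting $(B_j)$.

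(b) Remove the points of $S$ one at a time, each time choosing a point supplied by $(B_j)$. A point removed while it has $i$ remaining neighbours satisfies $\Delta f\ge j+1-2m+i$. The numbers $i$ sum to the number of edges inside $S$, which is $m|S|-\frac12|\partial S|$. ∎

**Lemma 6 (partial maxima).** Let $g:\mathbb Z^m\times\mathbb Z^n\to\mathbb Z$ satisfy $(B_j)$ on $\Omega\times\mathbb Z^n$, and suppose each $g(p,\cdot)$ has finite support. Then $f(p)=\max_yg(p,y)$ satisfies $(B_j)$ on $\Omega$.

*Proof.* Given a nonempty finite $S\subset\Omega\cap\{f>0\}$, put $E=\{(p,y):p\in S,\ g(p,y)=f(p)\}$. This is a nonempty finite subset of $\{g>0\}$. The function
$$F(p,y)=g(p,y)-f(p)+\mathbf 1_S(p)$$
equals $1$ on $E$ and is at most $0$ elsewhere. So on $E$ we have $-o_E\ge\Delta F=\Delta g-\Delta f-o_S$. At a point of $E$ with $\Delta g+o_E\ge j+1$, this gives $\Delta f+o_S\ge j+1$. ∎

In Sections 3–5 we use depth coordinates:
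$$U(x,y)=u(L-x,y),\qquad x\in\mathbb Z,\ y\in\mathbb Z^{d-1}.$$
Thus $U=0$ for $x\le0$, and the source is at $(L,0)$. By Lemma 4, $U(x,0)>0$ for $1\le x\le L$.

A site that has toppled has nonnegative final height, and at any other site $\Delta u\ge0$. So $-2d\le\Delta U\le k$ away from the source. Quadratic growth about $(0,y)$ gives a constant $C_0$ with
$$U(x,y)\le C_0x^2\qquad(0\le x\le L/3,\ y\in\mathbb Z^{d-1}).\tag{1}$$

## 3. An exact derivative bound from a killed walk

Write $y=(y',z)$ with $y'\in\mathbb Z^{d-2}$. This section proves the main estimate.

**Proposition 7.** For large $N$ there is an integer $\rho$ with $cL\le\rho<L$ such that
$$U(x,y',z)-U(x,y',z+1)\le z+1\qquad\text{for all }x\le\rho,\ y'\in\mathbb Z^{d-2},\ z\ge0 .$$

### 3.1 Doubling a variable

Consider the octant
$$W=\{(x,a,b)\in\mathbb Z^3:\ x>0,\ b-a>0,\ b+a>0\}.$$
Define
$$D(x,a,b)=\max_{y'}\,\bigl[U(x,y',a)-U(x,y',b)\bigr]\quad\text{on }W,$$
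and put $D=0$ off $W$. By Lemma 4, $D\ge0$. The displayed formula also holds at sites adjacent to $W$, since there $x=0$ or $b=|a|$.

**Lemma 8.** The function $D$ satisfies $(B_1)$ on $\{x<L\}$.

*Proof.* By Lemma 6, it suffices to show that $g(x,y',a,b)=U(x,y',a)-U(x,y',b)$ satisfies $(B_1)$ on $\{x<L\}\subset\mathbb Z^{d+1}$.

Let $E\subset\{g>0,\ x<L\}$ be nonempty and finite, and let $S$ be its projection to the coordinates $(x,y',a)$. Then $U>0$ on $S$, and $S$ avoids the source. Choose $p=(x,y',a)\in S$ with $\Delta U(p)+o_S(p)\ge k+1$. Then choose the largest $b$ with $(p,b)\in E$.

Since $(p,b+1)\notin E$, we have $o_E(p,b)\ge o_S(p)+1$. Therefore
$$\Delta g(p,b)+o_E(p,b)\ge\Delta U(p)-\Delta U(x,y',b)+o_S(p)+1\ge(k+1)-k+1=2.\qquad∎$$

It follows that $\Delta D\ge-1$ on average, whatever $d$ and $h$ are.

**Lemma 9.** For every $G\ge0$ with finite support in $\{x<L\}\subset\mathbb Z^3$,
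$$\sum G\,\Delta D\ge-\sum G-\tfrac12\sum_{\text{edges}}|\nabla G|.$$

*Proof.* Let $\Lambda\subset\{x<L\}$ be finite and put $S=\Lambda\cap\{D>0\}$. Let $n$ be the number of edges between $S$ and $\Lambda\setminus S$. Lemmas 5(b) and 8 give
$$\sum_S\Delta D\ge-|S|-\tfrac12\bigl(n+|\partial\Lambda|\bigr).$$
Also $\sum_{\Lambda\setminus S}\Delta D\ge n$, because $D\ge0$ everywhere, $D=0$ on $\Lambda\setminus S$, and $D\ge1$ on $S$. Hence $\sum_\Lambda\Delta D\ge-|\Lambda|-\frac12|\partial\Lambda|$.

Apply this to $\Lambda=\{G>s\}$ and integrate over $s>0$. ∎

### 3.2 The lifetime in the octant

Let $X_t$ be the continuous-time walk on $\mathbb Z^3$ with generator $\Delta$, so that it jumps to each neighbour at rate $1$. Let $\tau_W$ be its exit time from $W$. For a starting point $q=(r,a,b)\in W$, put
$$P=\tfrac12(b^2-a^2).$$

**Lemma 10.** There is an absolute constant $t_*$ such that
$$\mathbb P_q(\tau_W>t)\le rP\,(3t)^{-3/2}\qquad(t\ge t_*).$$
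Consequently, if $r^2\ge3t_*$, then $\mathbb E_q\tau_W\le\frac13r^2+\frac23P$.

*Proof.* Let $S_n$ be simple random walk on $\mathbb Z$ and let $\kappa_n=\max_i\mathbb P(S_n=i)$. By reflection, a walk started at $j\ge1$ avoids $0$ for $n$ steps with probability $\mathbb P(-j<S_n\le j)\le j\kappa_n$.

Stirling's formula gives $(n+1)\kappa_n^2\to2/\pi<2/3$. Let $\Pi_\lambda$ be Poisson with mean $\lambda$. Then $\mathbb E(\Pi_\lambda+1)^{-1}\le1/\lambda$, and $\mathbb P(\Pi_\lambda\le n_0)=o(1/\lambda)$ for each fixed $n_0$. So
$$\mathbb E\,\kappa_{\Pi_\lambda}^2\le\frac2{3\lambda}\qquad\text{for large }\lambda.$$

By time $t$, the first coordinate of $X$ makes $\Pi_{2t}$ jumps. Independently, the pair $(a,b)$ makes $\Pi_{4t}$ jumps. At each of the latter, $b-a$ and $b+a$ change by independent fair signs. Thus for large $t$,
$$\mathbb P_q(\tau_W>t)\le r\bigl(\mathbb E\kappa^2_{\Pi_{2t}}\bigr)^{1/2}\cdot(b-a)(b+a)\,\mathbb E\kappa^2_{\Pi_{4t}}\le\frac r{\sqrt{3t}}\cdot\frac{P}{3t}.$$
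Finally,
$$\mathbb E_q\tau_W\le\frac{r^2}3+rP\int_{r^2/3}^\infty(3t)^{-3/2}\,dt=\frac{r^2}3+\frac23P.\qquad∎$$

### 3.3 The Green function estimate

Fix an integer $M\ge1$ so large that
$$4C_0M^2\bigl(C_0M^{-9/4}+6e^{-\sqrt M/8}\bigr)\le\tfrac1{30}.\tag{2}$$
Put $r=\lfloor L/(3M+3)\rfloor$ and $R=Mr$, so that $r+R\le L/3$.

**Lemma 11.** For large $N$, every $q=(r,a,b)\in W$ satisfies $D(q)\le P+\frac25r^2$.

*Proof.* By (1) we may assume $P\le C_0r^2$. Let $\Omega=\{p\in W:|p-q|_\infty<R\}$, and let $\tau\le\tau_W$ be the exit time from $\Omega$. Let
$$G(p)=\mathbb E_q\int_0^\tau\mathbf 1\{X_t=p\}\,dt$$
be the Green function of the killed walk. Dynkin's formula and Lemma 9 give
$$D(q)=\mathbb E_qD(X_\tau)-\sum G\,\Delta D\ \le\ \mathbb E_qD(X_\tau)+\mathbb E_q\tau+\tfrac12\sum|\nabla G|.\tag{3}$$
We bound the three terms.

*The lifetime.* Lemma 10 gives $\mathbb E_q\tau\le\frac13r^2+\frac23P$.

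*The gradient term.* We have $-\Delta G=\delta_q$ on $\Omega$ and $G=0$ off $\Omega$. So $\sum|\nabla G|^2=G(q)$, which is bounded by an absolute constant since the walk on $\mathbb Z^3$ is transient. Only $O(R^3)$ edges meet $\Omega$. By Cauchy–Schwarz the last term of (3) is $O(R^{3/2})$, hence at most $r^2/30$ for large $N$.

*The boundary term.* We have $D(X_\tau)=0$ unless $X_\tau\in W$. In that case $D(X_\tau)\le4C_0M^2r^2$ by (1).

Put $t_0=M^{3/2}r^2$. If $X_\tau\in W$, then either $\tau_W>t_0$, or some coordinate has moved by $R$ by time $t_0$. The first event has probability at most $C_0M^{-9/4}$, by Lemma 10.

For the second event, let $Y_t$ be plus or minus a coordinate of $X_t-q$. Then $\exp(\theta Y_t-t(2\cosh\theta-2))$ is a martingale, and $2\cosh\theta-2\le2\theta^2$ for $0\le\theta\le1$. The maximal inequality with $\theta=R/(4t_0)$ gives
$$\mathbb P\Bigl(\sup_{t\le t_0}Y_t\ge R\Bigr)\le e^{-R^2/(8t_0)}=e^{-\sqrt M/8}.$$
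There are six choices of $Y$, so (2) gives $\mathbb E_qD(X_\tau)\le r^2/30$.

Since $\frac13+\frac1{30}+\frac1{30}=\frac25$, the lemma follows. ∎

### 3.4 Proof of Proposition 7

What matters in Lemma 11 is that $\frac25<\frac12$. Write $\langle n\rangle=n(n+1)/2$, an integer-valued function with second difference $1$. Put $\rho=\lfloor r/10\rfloor$ and
$$\psi(x,a,b)=\langle b\rangle-\langle a\rangle+\langle(x-\rho)_+\rangle .$$
Then $\Delta\psi\le1$. For $|a|\le b$ we have $\langle b\rangle-\langle a\rangle\ge P\ge0$.

We apply Lemma 5(a) with $j=1$ on $W\cap\{x<r\}$.

- At boundary sites outside $W$, we have $D=0\le\psi$.
- At boundary sites with $x=r$, we have $\langle r-\rho\rangle\ge\frac{81}{200}r^2>\frac25r^2$. So $D\le\psi$ by Lemma 11.
- The set where $D>\psi$ in this region is finite, because $D$ is bounded and $P\ge b/2$ on $W$.

Hence $D\le\psi$ on $W\cap\{x<r\}$. Taking $1\le x\le\rho$ and $(a,b)=(z,z+1)$ proves the proposition, the case $x\le0$ being trivial. ∎

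## 4. Dimensional reduction

For $1\le m\le d$, let $U_m$ be the function on $\mathbb Z^m$ obtained from $U$ by setting the last $d-m$ coordinates to zero.

**Proposition 12.** For large $N$ and every $m$, we have $\Delta U_m\le k$ on $\{x\le\rho-1\}$.

*Proof.* This holds for $m=d$. Assume it for $V=U_{m+1}$, and write $V=V(p,z)$ with $p\in\mathbb Z^m$. By Proposition 7 and symmetry,
$$z\mapsto V(p,z)+\langle z\rangle\ \text{ is nondecreasing on }z\ge0\text{ whenever }p\text{ has depth at most }\rho.\tag{4}$$

Fix $p$ of depth at most $\rho-1$. Let $z\ge0$ be the largest integer with $V(p,z)+\langle z\rangle=V(p,0)$. It exists because $V\ge0$.

The second difference of $V(p,\cdot)$ at $z$ is nonnegative. Indeed, maximality of $z$ gives $V(p,z+1)-V(p,z)\ge-z$. If $z\ge1$, then (4) gives $V(p,z-1)-V(p,z)=z$. If $z=0$, we use $V(p,-1)=V(p,1)$.

For each neighbour $p'$ of $p$, (4) gives
$$V(p',z)-V(p,z)\ge V(p',0)-\langle z\rangle-V(p,z)=V(p',0)-V(p,0).$$
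Summing, $\Delta U_m(p)\le\Delta V(p,z)\le k$. ∎

*Proof of Theorem 2.* Choose $c$ with $cL\le\rho-1$. Proposition 12 and symmetry give $\Delta u_m\le k$ on $A_m$.

By Lemma 4, $u_m(p)=\max_yu(p,y)$. So by Lemma 6, $u_m$ satisfies $(B_k)$ on $\mathbb Z^m\setminus\{0\}$. Lemma 5(a) on $A_m$ now shows that $u_m\le v$ for every competitor $v$. ∎

## 5. Flat faces

We prove Theorem 1. Write $\mu=U_1$ and $v=U_2$, and let a double prime denote a second difference.

**The axis.** Proposition 12 gives $\mu''\le k$ for $x\le\rho-1$. In particular $1\le\mu(1)=\mu''(0)\le k$. As shown above, $\mu$ satisfies $(B_k)$ on $[1,\rho-1]$, where it is positive.

Applying $(B_k)$ to single points gives $\mu''\ge k-1$ there. If $\mu''=k-1$ at two points, the interval with those endpoints violates $(B_k)$. Hence
$$\mu''=k\text{ on }[1,\rho-1],\text{ except at no more than one point, where }\mu''=k-1.\tag{5}$$
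Put $Q(x)=kx(x-1)/2$. By (5), the increments of $\mu-Q$ on $[0,\rho]$ lie in $[0,k]$. So
$$Q(x)\le\mu(x)\le Q(x)+kx\qquad(0\le x\le\rho).\tag{6}$$

Consider the integer-valued function $w(x,z)=Q(x)-v(x,z)$ for $0\le x\le\rho$. It satisfies $w\le kx^2/2$, and $w\le0$ on both axes. By Proposition 12, it is subharmonic *in two dimensions* for $1\le x\le\rho-1$.

Steps 1 and 2 below are lattice versions of the argument in [K]. Step 3 upgrades their conclusion to an exact identity.

**Step 1. There is an integer $j$ with $cL\le j\le\rho/2$ such that $w\le j^2/400$ on the triangle $\mathcal T=\{x,z\ge0,\ x+z\le j\}$.**

The sector $\Sigma=\{0<z<100kx\}$ has opening $\theta_0<\pi/2$. The subharmonic function $g=w-xz/200$ is nonpositive on the part of the quadrant outside $\Sigma$.

Choose $2<\gamma<\beta<\pi/\theta_0$. In polar coordinates for $p=(x,z)$, put
$$\varphi(p)=|p|^\gamma\cos\bigl(\beta(\theta-\theta_0/2)\bigr).$$
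On a slightly wider sector, $\varphi\ge c|p|^\gamma$. There, Taylor's formula gives
$$\Delta\varphi=(\gamma^2-\beta^2)|p|^{-2}\varphi+O(|p|^{\gamma-4}).$$
So there is a constant $r_0$ such that every $p\in\Sigma$ with $|p|>r_0$ has $\Delta\varphi(p)\le0$ and has all its neighbours in the wider sector.

Apply the maximum principle on $\Sigma\cap\{r_0<|p|<\rho-1\}$. We have $g\le0$ on the lateral boundary, $g\le kr_0^2$ on the inner boundary, and $g\le k\rho^2\le C\rho^{2-\gamma}\varphi$ on the outer boundary. Therefore
$$g(p)\le kr_0^2+C\rho^{2-\gamma}|p|^\gamma$$
at all points of the quadrant with $|p|<\rho-1$.

Take $j=\lfloor\eta\rho\rfloor$ for a small constant $\eta>0$. For large $N$ we get $g\le kr_0^2+C\eta^{\gamma-2}j^2\le j^2/800$ on $\mathcal T$. Since $xz/200\le j^2/800$ on $\mathcal T$, the claim follows.

**Step 2. We have $v(x,z)\ge Q(x)$ whenever $x,z\ge0$ and $x+z\le j/2$.**

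Let $\phi=\frac1{50}(x+z-j/2)_+^2$. Then $\Delta\phi\le\delta:=\frac{4}{50}$. Suppose $w-\phi$ has a positive maximum $\lambda$ on $\mathcal T$, and choose a maximizer $p=(x,z)$ with $z$ as small as possible.

We have $x,z\ge1$, since $w\le0$ on the axes. We also have $x+z\le j-2$, since for large $j$ we have $\phi\ge j^2/400$ where $x+z\ge j-1$.

The function $f=\phi+\lambda-w$ is nonnegative on $\mathcal T$ and vanishes at $p$. It satisfies $\Delta f\le\delta$ at $p$ and at $(x+1,z)$. The first inequality gives $f(x+1,z)\le\delta$. The second then gives $f(x+1,z-1)\le5\delta<1$.

But $\phi$ takes the same value at $p$ and at $(x+1,z-1)$, so $f(x+1,z-1)=w(p)-w(x+1,z-1)$ is an integer. It is therefore zero, contradicting the choice of $p$. Thus $w\le\phi$ on $\mathcal T$, which proves the claim.

**Step 3. With $n=\lfloor j/(20k)\rfloor$, we have $v(x,z)=\mu(x)$ for $0\le x,z\le n$.**

Define $\nu:[0,2n]\cap\mathbb Z\to\mathbb Z$ by $\nu=\mu$ on $[0,n]$ and $\nu''=k-1$ on $[n,2n-1]$. By (5), $\nu\le\mu$, and $\nu''\ge k-1$ on $[1,2n-1]$. Since the increments of $\mu-Q$ are at most $k$, for large $N$ we have
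$$\nu(2n)-Q(2n)\le2kn-\langle n\rangle\le0.$$

Put $\omega(x,z)=\nu(x)-v(x,z)$ on $[0,2n]\times[0,5kn]$. Step 2 applies throughout this rectangle. Together with (6) and Proposition 12, it gives:

- $\omega\le2kn$ everywhere in the rectangle;
- $\omega\le0$ on the sides $x=0$, $x=2n$ and $z=0$;
- $\Delta\omega\ge-1$ in the interior.

We show by induction that $\omega(\cdot,z_0)\le0$ for $0\le z_0\le n$. Assume this for some $z_0<n$. The function $\omega-\frac12(z-z_0)$ is then nonpositive on the boundary of $[0,2n]\times[z_0,z_0+4kn]$.

Suppose it has a positive maximum, and take a maximizer $(x,z)$ with $x$ as large as possible. By integrality, the increments of $\omega$ from $(x,z)$ to $(x+1,z)$ and to $(x,z-1)$ are at most $-1$. The other two increments are at most $0$. So $\Delta\omega(x,z)\le-2$, a contradiction.

Hence $\omega(\cdot,z_0+1)\le\frac12$, and so $\omega(\cdot,z_0+1)\le0$. This completes the induction. Thus $v(x,z)\ge\mu(x)$ on $[0,n]^2$, and Lemma 4 gives the reverse inequality.

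**Conclusion.** Let $1\le x\le n$ and $|y|_1\le n$. By symmetry we may assume that $y$ has nonnegative entries, with the first one largest. Move units one at a time from the other entries to the first. Lemma 4 and Step 3 give
$$\mu(x)\ge U(x,y)\ge v(x,|y|_1)=\mu(x).$$
So $U(x,y)=\mu(x)>0$. For $1\le x\le n-1$ and $|y|_1\le n-1$, the final height is therefore $h+\mu''(x)$, which is described by (5). Since $n\ge cL$, Theorem 1 follows. ∎

## 6. Convexity in the plane

Let $d=2$, return to the original coordinates, and write $T=T_N$. By Lemma 4 and symmetry,
$$T=\{(x,y)\in\mathbb Z^2:x\in I,\ |y|\le f(x)\},\qquad I=\{1-L,\dots,L-1\},$$
for an even function $f:I\to\mathbb Z_{\ge0}$. The idea is that the boundaries of $T$ and of a translate of $T$ cannot cross more than twice.

**Lemma 13.** For every nonzero $e\in\mathbb Z^2$, the sets
$$A=\{p:u(p)>u(p-e)\},\qquad B=\{p:u(p)<u(p-e)\}$$
are connected in $\mathbb Z^2$.

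*Proof.* Suppose a component $S$ of $A$ does not contain the origin. Put $v=u(\cdot-e)$ on $S$ and $v=u$ elsewhere. Then $v\le u$, so $\Delta v\le\Delta u$ off $S$.

At sites outside $S$ adjacent to $S$ we have $v=u\le u(\cdot-e)$. So $\Delta v(p)\le\Delta u(p-e)\le k$ for $p\in S$. Since $v<u$ on $S$, this contradicts least action. Hence $A$ is connected.

The set $B$ is a translate of the set $A$ defined with $-e$, so it is connected too. ∎

**Lemma 14.** Let $i\ge1$ and $x<x'$, with $x-i$ and $x'$ in $I$. Then
$$f(x')-f(x'-i)\le f(x)-f(x-i)+1.$$

*Proof.* Otherwise there is an integer $j$ with
$$f(x)-f(x-i)<j<f(x')-f(x'-i).$$
Apply Lemma 13 with $e=(i,j)$. The sets $A$ and $B$ are disjoint subsets of $T\cup(T+e)$.

The points $\alpha_0=(1-L,0)$ and $\alpha_1=(x',f(x'))$ lie in $T\setminus(T+e)\subset A$. The points $\beta_0=(L-1+i,j)$ and $\beta_1=(x,f(x-i)+j)$ lie in $(T+e)\setminus T\subset B$.

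Draw four lattice rays: left from $\alpha_0$, up from $\beta_1$, up from $\alpha_1$, and right from $\beta_0$. They are pairwise disjoint, and apart from their starting points they avoid $T\cup(T+e)$. They meet the boundary of a large square in the cyclic order listed, because $x<x'$.

Join $\alpha_0$ to $\alpha_1$ by a path in $A$, and $\beta_0$ to $\beta_1$ by a path in $B$. Adding the rays gives two disjoint lattice paths in the square whose endpoints alternate along its boundary. This contradicts the Jordan curve theorem. ∎

*Proof of Theorem 3.* Let $F$ be the least concave majorant of $f$, so that $\operatorname{conv}T=\{|x|\le L-1,\ |y|\le F(x)\}$. We must show that $F<f+1$ on $I$.

Call a triple $x_1<x_0<x_2$ in $I$ *bad* if $(x_0,f(x_0)+1)$ lies on or below the segment from $(x_1,f(x_1))$ to $(x_2,f(x_2))$. If $F\ge f+1$ somewhere, then a bad triple exists. Choose one with $x_2-x_1$ minimal. Since $f$ is even, we may assume $i:=x_0-x_1\le x_2-x_0$.

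Put $j=f(x_0)+1-f(x_1)$, and let $\mathcal L$ be the line through $(x_1,f(x_1))$ with direction $(i,j)$. It passes through $(x_0,f(x_0)+1)$. Badness says that $(x_2,f(x_2))$ lies on or above $\mathcal L$.

Lemma 14, with $x=x_0$ and $x'=x_2$, gives $f(x_2-i)\ge f(x_2)-j$. So $(x_2-i,f(x_2-i))$ also lies on or above $\mathcal L$.

Now $x_2-i\ge x_0$, and equality is impossible because $(x_0,f(x_0))$ lies strictly below $\mathcal L$. So $(x_1,x_0,x_2-i)$ is a shorter bad triple, a contradiction. This proves $T=\operatorname{conv}(T)\cap\mathbb Z^2$.

The set $\operatorname{conv}T$ is convex and invariant under sign changes. Rounding the coordinates of any of its points towards zero therefore gives a point of $T$. So $T$ and $\operatorname{conv}T$ are within Hausdorff distance $\sqrt2$, and every limit shape $K$ is convex. It has nonempty interior, since it contains $\pm\ell e_1$ and $\pm\ell e_2$.

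Finally let $h=0$, so $k=3$. Clearly $s_\infty=0$ almost everywhere outside $K$. Consider a closed square, with sides parallel to the axes, in the interior of $K$ and away from the origin. Along the subsequence defining $K$, it eventually lies in $N^{-1/2}\operatorname{conv}T_N$, so all the corresponding lattice sites have toppled.

By Lemma 5(b), the mean final height over these sites is at least $2-o(1)$. Thus $s_\infty\ge2$ almost everywhere on $K$, and $K$ is the support of $s_\infty$. All subsequential limits therefore agree, and by compactness the whole sequence converges. ∎
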